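\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\G}{\mathcal G}
\newcommand{\Q}{\mathcal Q}
\newcommand{\B}{\mathcal B}
\newcommand{\Lie}{\mathcal L}
\newcommand{\Neu}{\mathcal N}
\newcommand{\Sch}{\mathcal S}
\newcommand{\sC}{\mathsf C}
\newcommand{\sD}{\mathsf D}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\seq}[1]{\langle#1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dive}{div}

\begin{document}

\title[Magnetic Schr\"odinger equation on non-trapping manifolds]{Stable determination of the metric and the potentials in the dynamical magnetic Schr\"odinger equation on non-trapping manifolds}
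\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the recovery of a Riemannian metric, a magnetic potential and an electric potential from the Dirichlet-to-Neumann map of the dynamical Schr\"odinger equation on a compact manifold of dimension $n\ge2$. For non-trapping metrics we prove that all three are determined, up to gauge, with H\"older stability of any exponent less than one, under a priori bounds on finitely many derivatives. Conjugate points and non-convex boundaries are allowed. The two sets of coefficients need not be close and need not agree at the boundary. We also show that the exponent one is never attained, and that on some trapping manifolds no H\"older estimate holds, even for the electric potential alone.\\
{\bf Keywords:} Stability estimates, magnetic Schr\"odinger equation, Dirichlet-to-Neumann map, non-trapping metrics, backscattering.
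\end{abstract}

\maketitle

\section{Introduction and main results}

We ask how stably the coefficients of a dynamical Schr\"odinger equation can be recovered from boundary measurements. Let $M$ be a smooth compact connected manifold of dimension $n\ge2$ with non-empty boundary. The unknown is a triple $c=(g,A,V)$, where $g$ is a Riemannian metric, $A=a_jdx^j$ a real $1$-form and $V$ a real function. Write $d_A=d-iA$ and
$$
\mathcal H_c=\frac1{\sqrt{|g|}}\sum_{j,k=1}^n(\p_j-ia_j)\sqrt{|g|}\,g^{jk}(\p_k-ia_k)+V,\qquad P=P_c=-\mathcal H_c .
$$
For $T>0$ let $Q=(0,T)\times M$ and $\Sigma=(0,T)\times\p M$, and consider
\begin{equation}\label{ibvp}
(i\p_t+\mathcal H_c)u=0\ \text{ in }Q,\qquad u(0,\cdot)=0\ \text{ in }M,\qquad u=f\ \text{ on }\Sigma .
\end{equation}
Fix a smooth positive measure $d\sigma$ on $\p M$; when $g$ is known we take $d\sigma=d\sigma_g$. The Dirichlet-to-Neumann (DN) map sends $f$ to the flux of $u$ through the boundary,
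$$
\Lambda_cf=\Neu_cu:=\frac{d\sigma_g}{d\sigma}\,(\p_\nu-iA(\nu))u\big|_{\Sigma},
$$
where $\nu$ is the outward unit normal.

A \emph{gauge transformation} is a pair $(\Psi,G)$ of class $C^2$, where $\Psi$ is a diffeomorphism of $M$ equal to the identity on $\p M$, and $G:M\to S^1$ equals $1$ on $\p M$. The triple
$$
c^{\Psi,G}=(\Psi^*g,\ \Psi^*A-iG^{-1}dG,\ \Psi^*V)
$$
has the same DN map as $c$, because $u\mapsto G\,\Psi^*u$ maps solutions to solutions. The boundary control method shows that this is the only obstruction to uniqueness for this problem and for the related hyperbolic and spectral problems; see Belishev and Kurylev \cite{BK} and \cite{KKL,KOP}. On general manifolds the known stability is of double logarithmic type \cite{BILL}.

H\"older estimates have mostly been obtained by reduction to the geodesic ray transform. On a known simple manifold, Bellassoued and Dos Santos Ferreira \cite{BD} recovered $V$. Bellassoued \cite[Theorem 1.3]{B} then recovered $V$ together with the solenoidal part $A^s$ of $A$, with some exponent $\kappa\in(0,1)$. He assumed that the two pairs of potentials agree near $\p M$ and that $A_1^s-A_2^s$ is small. Kian and Tetlow \cite{KT} removed the smallness assumption and allowed time dependence, again on simple manifolds; see \cite{LQSY} for spectral data. Arnaiz and Guillarmou \cite{AG} recovered $V$, or a conformal factor close to $1$, on manifolds with strictly convex boundary, no conjugate points and hyperbolic trapped set. They point out that stability for non-simple metrics is an open question, and they expect H\"older estimates to fail in general.

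For the wave equation, Stefanov and Uhlmann \cite{SU1} and Montalto \cite{Mo} proved H\"older stability for an unknown metric close to a generic simple one. Bao and Zhang \cite{BZ} and Stefanov, Uhlmann and Vasy \cite{SUV} treated conformal factors under conditions on the caustics or under a convex foliation condition. Filippas and Oksanen \cite{FO} obtained Lipschitz stability for a potential, from different data, under a null-cone foliation condition. Exponents close to $1$ in the Euclidean case appear in \cite{BY}. Instability results are given in \cite{KRS} and, for measurements made on one side of an obstacle, in \cite{BLOS}.

In this paper we show that the absence of trapped geodesics is enough for H\"older stability, with any exponent less than one and with the metric among the unknowns. The ray transform is not used.

\subsection{Notations and well-posedness}
Norms are taken with respect to a fixed smooth reference metric. We use the following standard estimate. For every $r$ there is $r'$ such that
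\begin{equation}\label{reg}
\norm{u}_{C^r(\overline Q)}\le C\big(\norm{(i\p_t-P)u}_{C^{r'}(\overline Q)}+\norm{u|_\Sigma}_{C^{r'}(\overline\Sigma)}\big)
\end{equation}
whenever $u$ vanishes near $t=0$, or near $t=T$. Here $C$ depends on $T$, $\norm{c}_{C^{r'}}$ and a lower bound for $g$. To prove it, one subtracts an extension of the boundary value, differentiates Duhamel's formula in $t$, and applies elliptic regularity.

As in \cite{B}, $\norm{\Lambda}$ denotes the operator norm from
$$
H^{2,1}_0(\Sigma)=\{f\in H^2(0,T;L^2(\p M))\cap L^2(0,T;H^1(\p M)):\ f(0)=\p_tf(0)=0\}
$$
to $L^2(\Sigma)$. For an integer $\ell\ge2$ we also use the weaker norm
$$
\norm{\Lambda}_{(\ell)}=\sup\big\{|(\Lambda f,f')_{L^2(\Sigma)}|:\ f,f'\in C_c^\infty(\Sigma),\ \norm f_{C^\ell}\le1,\ \norm{f'}_{C^\ell}\le1\big\}\le C\norm\Lambda .
$$
For large $\ell$ the DN map is continuous in this norm with respect to all the coefficients (Lemma \ref{lin}). Strong operator norms may be discontinuous with respect to the metric \cite{SUV}.

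\subsection{Stable determination}
\begin{definition}
A metric $g$ on $M$ is non-trapping if $M$ contains no unit speed geodesic defined on all of $\R$. Geodesics are allowed to touch $\p M$.
\end{definition}

Let $\G$ be a set of non-trapping $C^2$ metrics which is compact in the $C^2$ topology. It may consist of a single metric. The admissible coefficients are
$$
\mathscr C(m,k)=\{c=(g,A,V)\text{ smooth}:\ g\in\G,\ \norm{c}_{C^k(M)}\le m\}.
$$

\begin{theorem}\label{main}
Let $T>0$, $\ell\ge2$ and $\kappa\in(0,1)$. There is $k$ such that for every $m>0$ there is $C>0$ with the following property. For all $c_1,c_2\in\mathscr C(m,k)$ there is a gauge transformation $(\Psi,G)$ such that
\begin{equation}\label{mainest}
\norm{c_1-c_2^{\Psi,G}}_{C^0(M)}\le C\norm{\Lambda_{c_1}-\Lambda_{c_2}}_{(\ell)}^{\kappa}.
\end{equation}
If $g_1=g_2$, one can take $\Psi=\mathrm{id}$.
\end{theorem}

For a known metric write $\Lambda_{A,V}$ for the DN map. Recall that $A^s$ is the $L^2$ projection of $A$ onto the orthogonal complement of $\{d\varphi:\varphi\in H^1_0(M)\}$.

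\begin{corollary}\label{cor}
Let $(M,g)$ be smooth and non-trapping, $T>0$ and $\kappa\in(0,1)$. There is $k$ such that, for all smooth potentials bounded by $m$ in $C^k(M)$,
$$
\norm{dA_1-dA_2}_{H^{-1}(M)}+\norm{V_1-V_2}_{L^2(M)}\le C\norm{\Lambda_{A_1,V_1}-\Lambda_{A_2,V_2}}^\kappa ,
$$
where $C$ depends only on $M,g,T,\kappa,m$. If $M$ is simply connected with connected boundary, in particular if it is simple, the same bound holds for $\norm{A_1^s-A_2^s}_{L^2(M)}$.
\end{corollary}

It is natural to ask whether one can take $\kappa=1$, and whether the geometric hypothesis can be dropped. Both answers are negative.

\begin{theorem}\label{sharp}
\emph{(a)} On every smooth $(M,g)$ and for every $k\ge1$ there are potentials $V_\mu\in C_c^\infty(M^{\rm int})$, $\mu\in\mathbb N$, bounded in $C^k(M)$, such that for large $\mu$
$$
\norm{V_\mu}_{L^2(M)}\ge C^{-1}\mu^{-k},\qquad \norm{\Lambda_{0,V_\mu}-\Lambda_{0,-V_\mu}}\le C\mu^{-k-1}.
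$$
Hence under a $C^k$ bound the exponent cannot exceed $k/(k+1)$.

\emph{(b)} In every dimension $n\ge2$ there is a smooth $(M,g)$ with strictly convex boundary on which, for every $k\ge1$, these potentials can be chosen with
$$
\norm{\Lambda_{0,V_\mu}-\Lambda_{0,-V_\mu}}=O(\mu^{-\infty}).
$$
On this manifold no H\"older estimate holds, whatever $k$, $\kappa$ and $T$ are.
\end{theorem}

We note three limitations. We bound $k$ derivatives of $V$, whereas \cite{B} needs only a $W^{1,\infty}$ bound. By Theorem \ref{sharp}(a) this is unavoidable for exponents near $1$, but we do not know whether a small exponent is possible for Lipschitz potentials on all non-trapping manifolds. The constant $C$ comes from a compactness argument and is not explicit. Finally, some trapping manifolds do admit H\"older estimates \cite{AG}, and we do not characterize them.

The proof uses two Gaussian beams which collide almost head-on at a point $x$. Their product tests the perturbation of the coefficients at $x$, at twice the frequency of the beams. This principle is familiar from seismic imaging, where further collisions of the two rays are a known obstruction \cite{St}; see also \cite{DKLLS}. Our main observation is that another head-on collision would close up a geodesic. On a non-trapping manifold, every further collision therefore tests a frequency which is lower by a fixed factor. In a norm of sufficiently negative order these contributions are small and can be absorbed. Low frequencies are then handled by a linearized form of the boundary control method; for another such linearization see \cite{OYY}. The passage from the linear to the nonlinear estimate follows Stefanov and Uhlmann \cite{SU2}.

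The paper is organized as follows. Section \ref{s2} studies collisions of geodesics and wave packets. In Section \ref{s3} we construct the beams and compute their interaction. Section \ref{s4} gives the high frequency estimate, and Section \ref{s5} two uniqueness results. Theorem \ref{main} is proved in Section \ref{s6}, and Theorem \ref{sharp} in Section \ref{s7}.

\section{Geodesics and wave packets on a non-trapping manifold}\label{s2}

Let $N$ be the double of $M$ and $\Omega=N\setminus M$. Using a Seeley extension operator and a cutoff, we extend all triples with $g\in\G$ to $N$, boundedly and continuously in every $C^r$ norm. We identify vectors with covectors. We write $\norm\cdot_r$ for the norm of $H^r(N)$, $\seq{\cdot,\cdot}$ for the bilinear pairing of tensor fields defined by $g$ and $dv_g$, and $(\cdot,\cdot)$ for the Hermitian one.

We distinguish two kinds of constants. \emph{The letter $C_0$ denotes constants which depend only on $\G$.} Constants $C$ and the symbols $O(\cdot)$ and $o(\cdot)$ may also depend on $T$, on the Sobolev orders, and on bounds for finitely many derivatives of $c$. Only finitely many seminorms are used in the end, so these constants are uniform on $\mathscr C(m,k)$ once $k$ is large. The required value of $k$ does not depend on $m$.

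\subsection{Collisions of geodesics}
A \emph{configuration} consists of $g\in\G$, $x\in N$ and $\xi,w\in T_xN$ with $|\xi|=1$ and $w\perp\xi$. We set
$$
\xi_1=w+\xi,\quad \xi_2=w-\xi,\quad x_j(\tau)=\exp_x(\tau\xi_j),\quad \varrho(\tau)=d_g(x_1(\tau),x_2(\tau)).
$$
When $\varrho(\tau)$ is small we put $\eta(\tau)=\dot x_1(\tau)-\dot x_2(\tau)$, where $\dot x_2(\tau)$ is transported to $x_1(\tau)$ along the shortest geodesic. Note that $|\xi_1|=|\xi_2|$ and $|\eta(0)|=2$.

\begin{lemma}\label{geo}
There are $0<\eps_1<\eps<1/2$, $\vartheta\in(0,1)$, and finitely many pairs $\chi_1,\chi_2\in C_c^\infty(\R;[0,1])$ equal to $1$ on $[-\eps,\eps]$, all depending only on $\G$, with the following property. For every configuration with $|w|\le\eps$, one of the pairs satisfies, with $\chi=\chi_1\chi_2$:
\begin{enumerate}
\item[(i)] $d_g(x_j(\tau),M)\ge\eps_1$ on $\supp\chi_j'$, and $\varrho\ge\eps_1$ on $\supp\chi'$;
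\item[(ii)] $\varrho(\tau)\ge|\tau|$ for $|\tau|\le\eps$, and $\{\tau\in\supp\chi:\varrho(\tau)\le r\}$ has measure at most $C_0r$ for all $r>0$;
\item[(iii)] if $\tau\in\supp\chi$, $|\tau|\ge\eps$ and $\varrho(\tau)\le\eps_1$, then $\eps_1\le|\eta(\tau)|\le2\vartheta$.
\end{enumerate}
\end{lemma}

\begin{proof}
There is $\eps_0>0$ such that $\varrho(\tau)\ge|\tau|$ for $|\tau|\le\eps_0$ in all configurations with $|w|\le1$. Fix now a configuration with $w=0$. Then $x_1(\tau)=\gamma(\tau)$ and $x_2(\tau)=\gamma(-\tau)$ for a unit speed geodesic $\gamma$. Call $\tau$ a collision time if $\varrho(\tau)=0$. At such a time $\eta(\tau)=\dot\gamma(\tau)+\dot\gamma(-\tau)$ is not zero, since $x_1$ and $x_2$ are different solutions of the geodesic equation. So the collision times form a discrete symmetric set.

We take $\chi_2(\tau)=\chi_1(-\tau)$, with $\chi_1=1$ near $0$. If $x\notin M$, we support $\chi_1$ in an interval around $0$ on which $\gamma$ avoids $M$ and which contains no other collision time.

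Let $x\in M$. For small $r_0>0$ the neighborhood $M'=\{d_g(\cdot,M)<r_0\}$ does not contain arbitrarily long geodesic segments. Otherwise a limit of such segments, as $r_0\to0$, would be a complete geodesic in $M$. Hence the component $I$ of $0$ in $\gamma^{-1}(M')$ is bounded. Choose $\chi_1\in C_c^\infty(I)$ so that $\supp\chi_1'$ avoids the collision times and lies so close to the ends of $I$ that $\gamma\notin M$ there. If $\tau\ne0$ is a collision time in $\supp\chi$, then $[-|\tau|,|\tau|]\subset I$. The equality $|\eta(\tau)|=2$ would give $\dot\gamma(\tau)=\dot\gamma(-\tau)$, and $\gamma$ would be a closed geodesic in $M'$. Therefore $0<|\eta(\tau)|<2$.

These properties persist when the configuration is slightly perturbed. Away from the finitely many collision times in $\supp\chi$, the distance $\varrho$ stays bounded below. Near each of them, $\eta$ stays close to its unperturbed value, and in a chart one component of $x_1-x_2$ has derivative bounded away from zero. The latter gives the measure bound in (ii). The configurations with $w=0$ form a compact set, so finitely many such neighborhoods cover all configurations with $|w|$ small. It remains to take $\eps\le\eps_0$ small, and then $\eps_1<\eps$ small.
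\end{proof}

\subsection{Wave packets}
Fix a cutoff $\beta$ equal to $1$ near $0$ and supported below the injectivity radii of the metrics in $\G$. For $0<h\le1$, $\xi\in T_xN$ and a Schwartz function $a\in\Sch(T_xN)$, called the profile, put
$$
W_h[x,\xi,a](\exp_xv)=\beta(|v|)\,e^{i\xi\cdot v/h}\,a(v/\sqrt h).
$$
The profile may be tensor valued; components are then taken in normal coordinates at $x$. A family is \emph{negligible} if it is $O(h^\infty)$ in $C^\infty(N)$, and $\equiv$ means equality up to a negligible term.

We shall need to move the center of a packet. Let $x'=\exp_x(\sqrt h\,y')$ with $|y'|\le2h^{-1/10}$, and identify $T_{x'}N$ with $T_xN$ by parallel transport. For bounded $\xi$ and for $a$ bounded in $\Sch$,
\begin{equation}\label{move}
W_h[x',\xi,a]\equiv e^{-i\xi\cdot y'/\sqrt h}\,W_h[x,\xi,(a+r)(\cdot-y')],\qquad r=O(h^{1/5})\text{ in }\Sch .
\end{equation}
Indeed, the Christoffel symbols vanish at the origin of normal coordinates. So, with $v'=\sqrt h\,y'$, we have $\exp_{x'}^{-1}\exp_xv=v-v'+E(v,v')$, where $E$ vanishes to third order at $(0,0)$. Write $v=\sqrt h(y+y')$. Up to a negligible term we may cut off to $|y|\le h^{-1/10}$. There $E/h$ and the deviation from the identity of the change of frame are $O(h^{1/5})$, with all their $y$-derivatives. This proves \eqref{move}.

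For $\zeta=2\xi/h$ with $|\xi|=1$, set $\psi_{x,\zeta}=W_h[x,2\xi,e^{-|y|^2}]$. For a distributional tensor field $q$ on $N$, let $\widehat q(x,\zeta)$ be the tensor at $x$ obtained by pairing $q$ with $\psi_{x,\zeta}$ times constant tensors. Define
$$
[q]_s=\sup_{x\in N,\ |\zeta|\ge2}|\zeta|^{-s}\,|\widehat q(x,\zeta)| .
$$

\begin{lemma}\label{packet}
There is a continuous norm $\norm\cdot_*$ on $\Sch$, depending only on $\G$, such that the following holds for all integers $s,S\ge0$. If $\eps_1\le|\eta|\le2$ and $a$ stays in a bounded subset of $\Sch$, then as $h\to0$, uniformly in $q$,
\begin{equation}\label{pk1}
|\seq{q,W_h[x,\eta,a]}|\le(\norm a_*+o(1))\,(|\eta|/h)^s[q]_s+C\norm q_{-S}.
\end{equation}
Moreover,
\begin{equation}\label{pk2}
\norm q_{-s-n-1}\le C([q]_s+\norm q_{-S}).
\end{equation}
\end{lemma}

\begin{proof}
Replacing $h$ by $2h/|\eta|$ and dilating $a$, we may assume $|\eta|=2$. The Gabor inversion formula reads
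$$
a(y)=\iint\widetilde a(y',\eta')\,e^{i\eta'\cdot(y-y')-|y-y'|^2}\,dy'd\eta',
$$
where $a\mapsto\widetilde a$ is continuous from $\Sch(\R^n)$ to $\Sch(\R^{2n})$. Only the region $|y'|,|\eta'|\le h^{-1/10}$ gives a non-negligible contribution to $W_h[x,\eta,a]$. In this region put $x'=\exp_x(\sqrt h\,y')$ and $\zeta'=(\eta+\sqrt h\,\eta')/h$, so that $h|\zeta'|/2=1+O(h^{2/5})$. By \eqref{move}, up to a constant factor of modulus one,
$$
\psi_{x',\zeta'}\equiv W_h\big[x,\eta,\ e^{i\eta'\cdot(y-y')}\big(e^{-|y-y'|^2}+r(y-y')\big)\big],\qquad r=O(h^{1/5})\text{ in }\Sch .
$$
Integrating against $\widetilde a$, we find
$$
|\seq{q,W_h[x,\eta,a]}|\le(1+o(1))\norm{\widetilde a}_{L^1}(2/h)^s[q]_s+h^{1/5}|\seq{q,W_h[x,\eta,a']}|+C\norm q_{-S},
$$
with $a'$ bounded in $\Sch$. Apply the same inequality to $a'$ and repeat $5S$ times. Since packets are $O(h^{-S})$ in $H^S$, this gives \eqref{pk1}.

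Let $\phi$ be a cutoff in a chart. A partition of unity at scale $|\zeta|^{-1/2}$ splits $\phi(x)e^{i\zeta\cdot x}$ into $O(|\zeta|^{n/2})$ packets, with $h$ comparable to $|\zeta|^{-1}$ and profiles bounded in $\Sch$. By \eqref{pk1}, the Fourier transform of the localization of $q$ is bounded by $C(1+|\zeta|)^{s+n/2}([q]_s+\norm q_{-S})$. This implies \eqref{pk2}.
\end{proof}

\section{Gaussian beam solutions of the magnetic Schr\"odinger equation}\label{s3}

In the variable $\tau=(2t-T)/h$ the equation becomes $(ih\p_\tau-\frac12h^2P)u=0$. The next lemma is the classical propagation of coherent states, see for instance \cite{CR}. We recall the proof because we need to know what the leading term depends on.

\begin{lemma}\label{beam}
Let $I\ni0$ be a compact interval, $J\in\mathbb N$, $|\xi|\le2$, $x(\tau)=\exp_x(\tau\xi)$ and $a^0\in\Sch$. There is a finite sum $a=\sum_lh^{l/2}a_l$, with $a_l$ bounded in $C^\infty(I;\Sch)$ and $a_0(0)=a^0$, such that
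$$
u=e^{i\tau|\xi|^2/2h}\,W_h[x(\tau),\dot x(\tau),a(\tau)]
$$
satisfies $(ih\p_\tau-\frac12h^2P)u=O(h^J)$ in $C^J(I\times N)$. The Schwartz seminorms of $a_0(\tau)$ are bounded in terms of $\G$, $I$ and the seminorms of $a^0$ only.
\end{lemma}

\begin{proof}
Use normal coordinates $v$ at $x(\tau)$, in a parallel orthonormal frame. In this frame $\dot x(\tau)=\xi$ is constant. The time derivative at a fixed point of $N$ becomes $\p_\tau-Z$, where $Z$ is the vector field $\p_\tau\exp_{x(\tau)}v$. Let $R$ be the curvature tensor at $x(\tau)$, and put $\mathcal R_\tau(v)=R(\xi,v)v\cdot\xi$. The Jacobi equation gives
$$
Z=\xi-\tfrac13R(\xi,v)v+O(|v|^3),\qquad g^{jk}(v)\xi_j\xi_k=|\xi|^2+\tfrac13\mathcal R_\tau(v)+O(|v|^3).
$$
Substitute $u$ into the equation, put $v=\sqrt h\,y$, and expand the coefficients by Taylor's formula. The terms of order $1$ and $\sqrt h$ cancel. What remains is $h(L_0+\sqrt hL_1+hL_2+\cdots)a$, where the $L_j$ with $j\ge1$ are differential operators in $y$ with polynomial coefficients, and
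$$
L_0=i\p_\tau+\tfrac12\Delta_y-\tfrac12\mathcal R_\tau(y)+A(\dot x(\tau)).
$$
The last term only contributes a factor of modulus one. The propagator of $L_0$ is unitary. It conjugates $y$ and $\p_y$ into linear combinations of these operators, with coefficients given by solutions of the Jacobi equation. Hence it preserves $\Sch$, with bounds depending only on $I$ and on a bound for the curvature. We solve $L_0a_0=0$ and then $L_0a_l=-\sum_{j=1}^lL_ja_{l-j}$. With enough terms the error is $O(h^J)$ in $C^J$, and the cutoff $\beta$ adds a negligible error.
\end{proof}

Fix a configuration with $|w|\le\eps$, and the cutoffs of Lemma \ref{geo}. Let $u_1,u_2$ be the beams along $x_1,x_2$, both with initial profile
$$
a^0(y)=\exp\Big(-\frac12|y|^2-\frac{(w\cdot y)^2}{2(1-|w|^2)}\Big).
$$
This choice gives, by direct computation,
$$
a^0(y-\sigma\xi_1)\,a^0(y-\sigma\xi_2)=\exp\Big(-|y|^2-\frac{(\sigma-w\cdot y)^2}{1-|w|^2}\Big).
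$$
Therefore
\begin{equation}\label{gauss}
\int_\R a^0(y-\sigma\xi_1)\,a^0(y-\sigma\xi_2)\,d\sigma=\gamma_w\,e^{-|y|^2},\qquad\gamma_w=\sqrt{\pi(1-|w|^2)}>1.
\end{equation}
Consider the products
$$
\Pi_0=u_1\overline u_2,\qquad\Pi_1=ih\big(\overline u_2\,d_Au_1-u_1\overline{d_Au_2}\big),\qquad\Pi_2=-h^2\,d_Au_1\otimes\overline{d_Au_2},
$$
and the tensors $\pi_0=1$, $\pi_1=-2w$, $\pi_2=-\xi_1\otimes\xi_2$.

\begin{lemma}\label{inter}
Let $\zeta=2\xi/h$ and $j\in\{0,1,2\}$. For every tensor field $q$ of rank $j$ and all integers $s,S\ge0$,
$$
\Big|\frac1{\sqrt h}\int\chi(\tau)\seq{q,\Pi_j}\,d\tau-\gamma_w\,\widehat q(x,\zeta)\cdot\pi_j\Big|\le(C_0\vartheta^s+o(1))|\zeta|^s[q]_s+C\norm q_{-S},
$$
uniformly in $q$ and in the configuration. The constant $C_0$ does not depend on $s$.
\end{lemma}

\begin{proof}
Up to a negligible term, $h\,d_Au_l$ has the same form as $u_l$, with the leading profile multiplied by $i\dot x_l$. So the leading profiles of $\Pi_1$ and $\Pi_2$ differ from that of $\Pi_0$ by factors which are bounded by $C_0$, and which equal $\pi_1$ and $\pi_2$ at $\tau=0$. It is therefore enough to write the proof for $j=0$. The product $\Pi_0$ is negligible when $\varrho(\tau)\ge h^{2/5}$.

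Consider first $|\tau|\le\eps$. By Lemma \ref{geo}(ii) only $\tau=\sqrt h\,\sigma$ with $|\sigma|\le h^{-1/10}$ matters. Move both centers to $x$ by \eqref{move}, with $y'=\sigma\xi_l$. The constant phases cancel in the product, because $|\xi_1|=|\xi_2|$. Thus
$$
\Pi_0\equiv W_h\big[x,2\xi,\ (a^0+r_1)(y-\sigma\xi_1)\,\overline{(a^0+r_2)(y-\sigma\xi_2)}\big],\qquad r_l=o(1)\text{ in }\Sch .
$$
Since $|\xi_1-\xi_2|=2$, such products decay rapidly in $(y,\sigma)$. By \eqref{gauss},
$$
\frac1{\sqrt h}\int_{-\eps}^{\eps}\Pi_0\,d\tau\equiv\gamma_w\psi_{x,\zeta}+W_h[x,2\xi,r],\qquad r=o(1)\text{ in }\Sch .
$$
By \eqref{pk1}, the last term contributes at most $o(1)|\zeta|^s[q]_s+C\norm q_{-S}$.

Now let $\tau\in\supp\chi$ with $|\tau|\ge\eps$ and $\varrho(\tau)\le h^{2/5}$. Write $x_2(\tau)=\exp_{x_1(\tau)}(\sqrt h\,y')$. By \eqref{move}, $\Pi_0\equiv W_h[x_1(\tau),\eta(\tau),b]$ with $b(y)=b_1(y)\overline{b_2(y-y')}$. Up to constant factors of modulus one, $b_1$ and $b_2$ differ from the leading profiles of the beams by $o(1)$ in $\Sch$. Hence $(1+|y'|^2)b$ is bounded in $\Sch$. By the last assertion of Lemma \ref{beam}, its $\norm\cdot_*$ norm is at most $C_0+o(1)$. Lemma \ref{geo}(iii) and \eqref{pk1} now give
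$$
|\seq{q,\Pi_0}|\le\frac{(C_0+o(1))\,\vartheta^s|\zeta|^s[q]_s+C\norm q_{-S}}{1+\varrho(\tau)^2/h}.
$$
Finally $\int_{\supp\chi}(1+\varrho^2/h)^{-1}d\tau\le C_0\sqrt h$, by the measure bound in Lemma \ref{geo}(ii).
\end{proof}

\section{Stable determination of the high frequencies}\label{s4}

\subsection{Preliminary estimates}
Let $F=(F_2,F_1,F_0)$ consist of a symmetric $2$-tensor, a $1$-form and a function on $N$, with real distribution coefficients. We view $F$ as a variation of $c$. Put
\begin{equation}\label{qj}
q_2=F_2,\qquad q_1=F_1,\qquad q_0=\tfrac14\Delta_g\tr_gF_2-F_0,
\end{equation}
and
$$
\Q_F(u,v)=-\seq{q_2,d_Au\otimes\overline{d_Av}}+i\seq{q_1,\overline v\,d_Au-u\,\overline{d_Av}}+\seq{q_0,u\overline v}.
$$
This Hermitian form defines a differential operator of order at most two, also denoted by $\Q_F$, and this operator determines $F$.

If $F$ is supported in $M$, then $\Q_F(u,v)$ depends only on the restrictions of $u$ and $v$ to $M$. In that case we define
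$$
((\B_cF)f,f')=\int_0^T\Q_F(u^f,v^{f'})\,dt,\qquad f,f'\in C_c^\infty(\Sigma).
$$
Here $u^f$ solves \eqref{ibvp}, and $v^{f'}$ solves the same equation with boundary value $f'$ and $v^{f'}(T)=0$. Triples $F$ given on $M$ are always extended by zero.

Since $\norm\cdot_{(\ell)}$ decreases with $\ell$, we may assume from now on that $\ell$ is large.

\begin{lemma}\label{lin}
If $c$ is bounded and $F=c'-c$ is small in $C^\ell(M)$, then
$$
\norm{\Lambda_{c'}-\Lambda_c}_{(\ell)}\le C\norm F_{C^\ell(M)},\qquad\norm{\Lambda_{c'}-\Lambda_c-\B_cF}_{(\ell)}\le C\norm F_{C^\ell(M)}^2 .
$$
\end{lemma}

\begin{proof}
Let $u=u^f$ and $v=v^{f'}$, and let $u'$ solve \eqref{ibvp} for $c'$. Set
$$
\mathcal E_c(u,v)=\int_Q\big(d_Au\cdot\overline{d_Av}-Vu\overline v-i\p_tu\,\overline v\big)\,dv_g\,dt .
$$
Green's formula gives $(\Lambda_{c'}f,f')=\mathcal E_{c'}(u',v)$ and $(\Lambda_cf,f')=\mathcal E_c(u,v)=\mathcal E_c(u',v)$. By \eqref{reg}, $\norm{u'-u}_{C^1}\le C\norm F_{C^\ell}\norm f_{C^\ell}$. Hence $((\Lambda_{c'}-\Lambda_c)f,f')$ equals the derivative of $c\mapsto\mathcal E_c(u,v)$ in the direction $F$, with $u,v$ held fixed, up to $O(\norm F_{C^\ell}^2\norm f_{C^\ell}\norm{f'}_{C^\ell})$.

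In this derivative, the variation of $dv_g$ contributes $\frac12\tr_gF_2$ times the integrand of $\mathcal E_c$. We use the identity
\begin{equation}\label{leib}
d_Au\cdot\overline{d_Av}-Vu\overline v-\tfrac12(\overline vPu+u\overline{Pv})=\tfrac12\Delta_g(u\overline v).
\end{equation}
At every point of $M$ we have $\int_0^T(\overline vPu-u\overline{Pv})\,dt=i\int_0^T\p_t(u\overline v)\,dt=0$. So this contribution is $\frac14\int_Q\tr_gF_2\,\Delta_g(u\overline v)$, and the whole derivative is $((\B_cF)f,f')$.
\end{proof}

For a real vector field $X$ and a real function $\varphi$, the infinitesimal gauge transformation is
$$
D_c(X,\varphi)=(\Lie_Xg,\ \Lie_XA+d\varphi,\ XV).
$$
It satisfies
\begin{equation}\label{comm}
\Q_{D_c(X,\varphi)}=YP-PY,\qquad Y=X+\tfrac12\dive X+i\varphi .
\end{equation}
Indeed, let $c_t$ be a smooth curve of triples on $N$ with $c_0=c$ and velocity $F$, and let $J_t=dv_{g_t}/dv_g$. By \eqref{leib}, $\Q_F$ is the derivative at $t=0$ of $J_t^{1/2}P_{c_t}J_t^{-1/2}$. If $c_t=c^{\Psi_t,G_t}$, this operator is the conjugate of $P$ by $J_t^{1/2}G_t\Psi_t^*$. When $\Psi_t$ is the flow of $X$ and $G_t=e^{it\varphi}$, the derivative of the latter is $Y$. By density, \eqref{comm} extends to distributions $X,\varphi$.

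\subsection{The estimate up to a compact error}
We say that $F\in L^2(M)$ is \emph{solenoidal} if $F_2$ and $F_1$ have zero $g$-divergence in the interior of $M$.

\begin{lemma}\label{fred}
There is an integer $S>n$, depending only on $\G$ and $\ell$, such that for large $k$, all $c\in\mathscr C(m,k)$ and all solenoidal $F\in L^2(M)$,
$$
\norm F_{1-S}\le C\big(\norm{\B_cF}_{(\ell)}+\norm F_{-S}\big).
$$
\end{lemma}

\begin{proof}
Let $s\ge4\ell+2$ be an integer to be chosen in Step 3. Put $S=s+n+2$ and $\mathfrak e=\norm{\B_cF}_{(\ell)}+\norm F_{-S}$.

\emph{Step 1: a gauge on $N$.} Write $\Lie X=\Lie_Xg$. The operator $E=\Lie^*\Lie$ is elliptic and non-negative on $N$. Put $X=E^{-1}1_{[1,\infty)}(E)\Lie^*F_2$. Define $\varphi$ in the same way from $F_1-\Lie_XA$, with $d$ in place of $\Lie$. Set
$$
\widetilde F=F-D_c(X,\varphi)\in L^2(N),
$$
and let $q_j$ be associated with $\widetilde F$ by \eqref{qj}. Then $\Lie^*q_2=1_{[0,1)}(E)\Lie^*F_2$, and similarly for $d^*q_1$. Elliptic estimates give
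\begin{equation}\label{g1}
\norm X_{1-S}+\norm\varphi_{1-S}+\sum_j\norm{q_j}_{-S-2}+\norm{\Lie^*q_2}_0+\norm{d^*q_1}_0\le C\mathfrak e .
\end{equation}
Since $\widetilde F\in L^2$, the number $\mathfrak m=\max_j[q_j]_{s-j}$ is finite.

Pair the divergences of $q_2$ and $q_1$ with $\psi_{x,\zeta}$ and integrate by parts. We have $h\nabla\psi_{x,\zeta}\equiv W_h[x,2\xi,2i\xi e^{-|y|^2}+o(1)]$, and likewise for $\psi_{x,\zeta}$ times a constant tensor. By \eqref{pk1} and \eqref{g1},
\begin{equation}\label{g2}
h^{-2}|\widehat q_2(\xi,\cdot)|+h^{-1}|\widehat q_1(\xi)|\le|\zeta|^s\big(o(1)\mathfrak m+C\mathfrak e\big).
\end{equation}
Here and below $\widehat q_j$ stands for the tensor $\widehat q_j(x,\zeta)$, with $\zeta=2\xi/h$.

\emph{Step 2: use of the data.} Take any configuration with $|w|\le\eps$, and the beams $u_1,u_2$ of Section \ref{s3} with $J$ large. For small $h$ the functions $U_j=\chi_j(\tau)u_j$, with $\tau=(2t-T)/h$, vanish near $t=0$ and near $t=T$. By Lemma \ref{geo}(i), the term containing $\chi_j'$ is negligible on $M$. So $U_j$ solves the Schr\"odinger equation in $Q$ up to as high a power of $h$ as we wish. By \eqref{reg}, $U_1$ and $U_2$ differ from the exact solutions with the same boundary values by such a power in $C^{S+2}(\overline Q)$. The boundary values are $O(h^{-2\ell})$ in $C^\ell$. Since $dt=\frac h2d\tau$, we obtain
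$$
\Big|\int\chi\,\Q_F(u_1,u_2)\,d\tau\Big|\le Ch^{-4\ell-1}\mathfrak e .
$$
By \eqref{comm}, \eqref{g1} and the equation satisfied by the beams on $N$,
$$
\Q_{D_c(X,\varphi)}(u_1,u_2)=\frac{2i}h\,\frac d{d\tau}(Yu_1,u_2)+O(\mathfrak e).
$$
Multiply by $\chi$ and integrate by parts. The operator $Y$ is local, and the centers of the beams are separated on $\supp\chi'$, so the result is $O(\mathfrak e)$. Therefore
\begin{equation}\label{g3}
\frac1{\sqrt h}\Big|\sum_{j=0}^2h^{-j}\int\chi\seq{q_j,\Pi_j}\,d\tau\Big|=\frac1{\sqrt h}\Big|\int\chi\,\Q_{\widetilde F}(u_1,u_2)\,d\tau\Big|\le C|\zeta|^s\mathfrak e .
\end{equation}

\emph{Step 3: absorption.} Apply Lemma \ref{inter} to $q_j$, with $s-j$ and $S+2$ in place of $s$ and $S$. With \eqref{g2} and \eqref{g3} this gives
$$
\big|\widehat q_0-2h^{-1}\widehat q_1(w)-h^{-2}\widehat q_2(w,w)\big|\le|\zeta|^s\big((C_0\vartheta^s+o(1))\mathfrak m+C\mathfrak e\big)
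$$
for all $w\perp\xi$ with $|w|\le\eps$. The coefficients of a quadratic polynomial are bounded by $C_0$ times its supremum on this ball. The components of $\widehat q_1$ and $\widehat q_2$ along $\xi$ are controlled by \eqref{g2}. Hence, uniformly in $x\in N$ as $|\zeta|\to\infty$,
$$
\max_j|\zeta|^{j-s}|\widehat q_j(x,\zeta)|\le(C_0\vartheta^s+o(1))\mathfrak m+C\mathfrak e .
$$
The constants $C_0$ and $\vartheta$ depend only on $\G$. We now fix $s$ so that $C_0\vartheta^s\le1/4$. For $|\zeta|$ above a threshold independent of $F$ and $c$, the term $o(1)$ is at most $1/4$. Below that threshold the left side is at most $C\mathfrak e$, by \eqref{g1}. Thus $\mathfrak m\le\mathfrak m/2+C\mathfrak e$. By \eqref{pk2} and \eqref{qj},
\begin{equation}\label{g4}
\norm{\widetilde F}_{1-S}\le C\mathfrak e .
\end{equation}

\emph{Step 4: return to $M$.} We use Ne\v cas' inequality
$$
\norm u_{H^r(\Omega)}\le C\big(\norm u_{H^{r-1}(\Omega)}+\norm{\nabla u}_{H^{r-1}(\Omega)}\big),
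$$
which holds on smooth bounded domains for every $r\in\mathbb Z$; see \cite{AmG}. Here $H^r(\Omega)$ is the space of restrictions of elements of $H^r(N)$. In $\Omega$ we have $\Lie_Xg=-\widetilde F_2$ and $d\varphi=-\widetilde F_1-\Lie_XA$. Moreover $\nabla^2X$ is a linear combination of the components of $\nabla\Lie_Xg$ and of curvature terms applied to $X$. Apply the inequality successively to $\nabla X$, $X$ and $\varphi$, using \eqref{g1} and \eqref{g4}. It shows that $X$ and $\varphi$ are $O(\mathfrak e)$ in $H^{2-S}(\Omega)$. Subtracting from $X$ and $\varphi$ extensions of these restrictions which are $O(\mathfrak e)$ in $H^{2-S}(N)$, we get
\begin{equation}\label{g5}
F=F'+D_c(X',\varphi'),\qquad\norm{F'}_{1-S}\le C\mathfrak e,
\end{equation}
with $F'$, $X'$ and $\varphi'$ supported in $M$.

Let $\Phi$ be a smooth triple on $N$. On $M$ define $R_c\Phi=\Phi-(\Lie_Zg,d\phi,0)$, where $Z$ and $\phi$ vanish on $\p M$ and are chosen so that $D_c^*R_c\Phi=0$. This is a triangular system. One first solves $d^*d\phi=d^*\Phi_1$, and then a Dirichlet problem for $\Lie^*\Lie Z$. The latter is uniquely solvable, by Korn's inequality and because a Killing field vanishing on $\p M$ is zero. By elliptic regularity $R_c$ is bounded on $H^{S-1}(M)$. Since $F$ is solenoidal,
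\begin{equation}\label{g6}
\seq{F,\Phi}=\seq{F,R_c\Phi}.
\end{equation}
By \eqref{g5} the right side equals $\seq{F',R_c\Phi}$, which is at most $C\mathfrak e\norm\Phi_{S-1}$ in modulus. This proves the lemma.
\end{proof}

\section{Uniqueness for the nonlinear and the linearized problems}\label{s5}

The results of this section will be applied to limits of admissible triples. We therefore assume only that the coefficients are of class $C^k$, with $k$ large. We use two known facts.

The first is that a tempered distribution supported in a half-line is zero if its Fourier transform vanishes on an interval. Indeed, the transform is the boundary value of a function holomorphic in a half-plane.

The second is Tataru's theorem \cite{Ta} in its global form, see \cite{KKL}. It holds for time independent coefficients, with a $C^1$ metric and bounded lower order terms.
\begin{itemize}
\item[(UC)] Let $u$ be a finite energy solution of $(\p_t^2+P)u=0$ in $\R\times M$. If its Cauchy data vanish on $(-r,r)\times O$, with $O\subset\p M$ open, then $u(t,x)=0$ for $|t|+d_g(x,O)<r$. The same holds for a solution in $\R\times N$ which vanishes on $(-r,r)\times O$, with $O\subset N$ open.
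\end{itemize}
By convolution in $t$, this extends to solutions with data in Sobolev spaces of negative order.

\subsection{The nonlinear problem}
The next lemma is well known for smooth coefficients \cite{BK,KKL,KOP}. We give a proof for finite regularity, using Belishev's algebra of distance functions \cite{Bel}.

\begin{lemma}\label{uniq}
If $\Lambda_{c_1}=\Lambda_{c_2}$, then $c_1=c_2^{\Psi,G}$ for a gauge transformation of class $C^{k+1}$. If $g_1=g_2$, then $\Psi=\mathrm{id}$.
\end{lemma}

\begin{proof}
Let $(\lambda_j,e_j)$ be the Dirichlet eigenpairs of $P_c$ on $M$, and let $a,b\in C^\infty(\p M)$. If $f=\alpha(t)a$, then for $t$ beyond the support of $\alpha$,
$$
u^f(t)=-i\sum_j\int e^{-i(t-t')\lambda_j}\alpha(t')\,dt'\ (a,\Neu_ce_j)\,e_j .
$$
So $\Lambda_c$ determines, on $(0,T)$, the Fourier transform of the tempered measure $\sum_j(a,\Neu_ce_j)(\Neu_ce_j,b)\delta_{\lambda_j}$. It therefore determines this measure. By unique continuation, $\Neu_c$ is injective on each eigenspace. Hence there is a unitary map $U:L^2(M,g_1)\to L^2(M,g_2)$ with $UP_1=P_2U$ and $\Neu_2U=\Neu_1$ on the domain of $P_1$.

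Let $O\subset\p M$ be open and $v\in L^2(M)$. By (UC) and finite speed of propagation, the flux of $P_j^{-1/2}\sin(t\sqrt{P_j})v$ vanishes on $(-r,r)\times O$ if and only if $v=0$ on $\{d_{g_j}(\cdot,O)<r\}$. Thus $U$ intertwines the spectral projections of the operators of multiplication by $d_{g_1}(\cdot,O)$ and by $d_{g_2}(\cdot,O)$, and so it intertwines these operators. Shrinking $O$, we get the same for $d_{g_j}(\cdot,y)$ with $y\in\p M$.

These functions separate points, because each point lies on the normal geodesic from any of its nearest boundary points. By the Stone--Weierstrass theorem, conjugation by $U$ is an automorphism of $C(M)$. So there is a homeomorphism $\Psi$ with
$$
U^{-1}v=G\,\Psi^*v\quad(v\in C(M)),\qquad d_{g_2}(\Psi(x),y)=d_{g_1}(x,y)\quad(y\in\p M),
$$
where $G=U^{-1}1$. The second identity shows that $\Psi$ fixes the boundary, and that $\Psi=\mathrm{id}$ if $g_1=g_2$.

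The operators $U^{\pm1}$ map $C_c^\infty(M^{\rm int})$ into the domains of high powers of $P_j$, hence into $C^3$. It follows that in the interior $G$ is $C^3$ and has no zeros, and that $\Psi$ is a $C^3$ diffeomorphism. Comparing principal symbols in $P_1(G\Psi^*v)=G\Psi^*P_2v$ gives $g_1=\Psi^*g_2$. Unitarity then gives $|G|=1$, and the lower order terms give $c_1=c_2^{\Psi,G}$. The transformation law of the Christoffel symbols and the equation $dG=i(A_1-\Psi^*A_2)G$ show that $\Psi$ and $G$ are $C^{k+1}$ up to the boundary. Finally $\Neu_2v=\Neu_1(G\Psi^*v)=G\,\Neu_2v$ for all smooth $v$ vanishing on $\p M$, so $G=1$ there.
\end{proof}

\subsection{The linearized problem}
\begin{lemma}\label{linuniq}
Let $S>n$, let $\sigma\ge S+2$ be an even integer, and let $k$ be large in terms of $\sigma$. Suppose that $g$ is non-trapping, that $F\in H^{-S}(N)$ is supported in $M$, and that $\B_cF=0$. Then $F=D_c(X,\varphi)$ with $X,\varphi\in H^{-\sigma}(N)$ supported in $M$.
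\end{lemma}

\begin{proof}
We work on $N$, where $P$ has eigenpairs $(\lambda_j,e_j)$. The operator $\Q=\Q_F$ is symmetric and bounded from $H^\sigma$ to $H^{-\sigma}$. Put
$$
\sC(t)=\cos(t\sqrt P),\qquad\sD(t)=-\int_0^t\frac{\sin((t-t')\sqrt P)}{\sqrt P}\,\Q\,\sC(t')\,dt' .
$$

\emph{Step 1: a linearized Blagoveshchenskii identity.} Let $a,b\in C_c^\infty(\Omega)$. For a function $\phi$ of one variable set
$$
\mathcal I(\phi)=\sum_{j,l}(a,e_j)\overline{(b,e_l)}\,\Q(e_j,e_l)\,\phi[\lambda_j,\lambda_l],\qquad\phi[\lambda,\lambda']=\int_0^1\phi'(\lambda'+\theta(\lambda-\lambda'))\,d\theta .
$$
For large $k$ the series converges absolutely whenever $\phi'$ is bounded on $[\min_j\lambda_j,\infty)$. It defines a tempered distribution supported in this half-line, and
$$
\mathcal I(e^{-it\lambda})=-i\int_0^t\Q\big(e^{-it'P}a,\,e^{-i(t'-t)P}b\big)\,dt' .
$$
For $\alpha_1,\alpha_2\in C_c^\infty((0,T))$, the functions
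$$
u(t)=\int_0^t\alpha_1(t')e^{-i(t-t')P}a\,dt',\qquad v(t)=\int_t^T\alpha_2(t')e^{-i(t-t')P}b\,dt'
$$
solve the Schr\"odinger equation in $Q$. They vanish near $t=0$ and near $t=T$ respectively. Cutting off their boundary values near the other end of $(0,T)$ does not change $\int_0^T\Q(u,v)\,dt$. This integral is therefore zero, by the hypothesis and by approximation of the boundary values using \eqref{reg}.

Letting $\alpha_1,\alpha_2$ tend to Dirac masses, we get $\mathcal I(e^{-it\lambda})=0$ for $0<t<T$. Hence $\mathcal I=0$. By dominated convergence, $\mathcal I$ also vanishes on $\phi(\lambda)=\cos(t\sqrt\lambda)\cos(t'\sqrt\lambda)$. The matrix elements of $\sD(t)$ are $\Q(e_j,e_l)$ times the divided differences of $\cos(t\sqrt\lambda)$. The Leibniz rule for divided differences now gives
\begin{equation}\label{blago}
(\sD(t)a,\sC(t')b)+(\sC(t)a,\sD(t')b)=0,\qquad t,t'\in\R .
\end{equation}

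\emph{Step 2: exact controllability.} Since $g$ is non-trapping, there are $L>0$ and a real $\rho\in C_c^\infty(\Omega)$ such that every geodesic of length $L$ in $N$ meets $\{\rho\ne0\}$. With $I=(-L-1,L+1)$ we have the observability estimate
\begin{equation}\label{obs}
\norm v_{-\sigma}^2\le C\int_I\norm{\rho\,\sC(t)v}_{-\sigma}^2\,dt ,
\end{equation}
compare \cite{BLR}. We recall the usual proof, which needs only finite regularity.

Suppose that $\norm{v_p}_{-\sigma}=1$ and that the right side tends to zero. By (UC), $v_p\to0$ weakly. Take $\lambda_0$ with $P+\lambda_0\ge1$, and put $w_p=(P+\lambda_0)^{-\sigma/2}\sC(t)v_p$. These solutions of the wave equation tend to zero weakly in $L^2(I\times N)$. Also $\rho w_p\to0$ strongly, because $[(P+\lambda_0)^{-\sigma/2},\rho]$ is compact from $H^{-\sigma}$ to $L^2$. A microlocal defect measure of $(w_p)$ is supported in the characteristic set and is invariant under the bicharacteristic flow \cite{Ge}. It vanishes over $I\times\{\rho\ne0\}$, hence over $(-1,1)\times N$. So $w_p\to0$ in $L^2((-\frac12,\frac12)\times N)$. This is impossible, since $\int_{-1/2}^{1/2}\cos^2(t\sqrt\lambda)\,dt$ has a positive lower bound on $\R$.

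By duality, \eqref{obs} says that $\phi\mapsto\int_I\sC(t)\rho\phi(t)\,dt$ maps $L^2(I;H^\sigma)$ onto $H^\sigma$. Let $\psi\mapsto\phi_\psi$ be a bounded right inverse, and define a bounded operator $K:H^\sigma\to H^{-\sigma}$ by
$$
K\psi=\int_I\sD(t)\rho\phi_\psi(t)\,dt .
$$
By \eqref{blago},
\begin{equation}\label{K}
(K\psi,\sC(t)a)=-(\psi,\sD(t)a),\qquad\psi\in H^\sigma,\ a\in C_c^\infty(\Omega),\ t\in\R .
\end{equation}
By (UC), the functions $\sC(t)a$ span a dense subspace of $H^{\sigma+2}$. Comparing \eqref{K} with \eqref{blago}, we see that $K\sC(t)a=\sD(t)a$ and that $K$ is skew-symmetric. Differentiating twice in $t$ gives $KP\sC(t)a=PK\sC(t)a+\Q\sC(t)a$. Therefore
\begin{equation}\label{QK}
\Q=KP-PK .
\end{equation}

\emph{Step 3: $K$ is local.} Let $O\subset\Omega$ be open and $B=\{d_g(\cdot,O)<r\}$. For $a\in C_c^\infty(O)$ and $|t|<r$, the distribution $\sD(t)a$ is supported in $B$, by finite speed of propagation. Suppose that $\psi$ vanishes on $B$. Then \eqref{K} shows that $\sC(t)K\psi=0$ on $(-r,r)\times O$, and (UC) gives $K\psi=0$ on $B$. By skew-symmetry, the Schwartz kernel of $K$ thus vanishes near every pair $(x,x')$ for which $d_g(x,y)\ne d_g(x',y)$ for some $y\in\Omega$.

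Every pair with $x\ne x'$ has this property. Otherwise, take a point $y\in\Omega\setminus\{x,x'\}$ at which the Lipschitz function $d_g(x,\cdot)=d_g(x',\cdot)$ is differentiable. The minimizing geodesics from $y$ to $x$ and to $x'$ then have the same initial direction and the same length, so $x=x'$. We conclude that the kernel is supported on the diagonal. So $K$ is a differential operator of finite order. Its coefficients lie in $H^{-\sigma}$, as one sees by applying $K$ to monomials in charts. They are supported in $M$, since $Ka=\sD(0)a=0$ for $a\in C_c^\infty(\Omega)$.

\emph{Step 4: $K$ has order at most one.} Suppose that $K$ has order $r\ge2$, with principal symbol $k_r\neq0$. The terms of order $r+1$ in \eqref{QK} give $\{k_r,|\xi|_g^2\}=0$. So the support of $k_r$ in $T^*N\setminus0$ is invariant under the geodesic flow. It is non-empty and lies over $M$, which contradicts the non-trapping condition.

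A skew-symmetric operator of order at most one has the form $X+\frac12\dive X+i\varphi$, with $X$ and $\varphi$ real. By \eqref{comm} and \eqref{QK}, $\Q_F=\Q_{D_c(X,\varphi)}$, and hence $F=D_c(X,\varphi)$.
\end{proof}

\section{Stable determination of the metric and the potentials}\label{s6}

\subsection{The linearized estimate}
\begin{lemma}\label{linstab}
Let $S$ be as in Lemma \ref{fred} and let $k$ be large. For all $c\in\mathscr C(m,k)$ and all solenoidal $F\in L^2(M)$,
$$
\norm F_{-S}\le C\norm{\B_cF}_{(\ell)} .
$$
\end{lemma}

\begin{proof}
Otherwise there are $c_p\in\mathscr C(m,k)$ and $F^p$, solenoidal for $g_p$, with $\norm{F^p}_{-S}=1$ and $\norm{\B_{c_p}F^p}_{(\ell)}\to0$. By Lemma \ref{fred}, $F^p$ is bounded in $H^{1-S}(N)$. Along a subsequence, $c_p\to c$ in $C^{k-1}$ with $g\in\G$, and $F^p\to F$ in $H^{-S}(N)$. The limit $F$ is supported in $M$ and is not zero.

For fixed boundary data the solutions converge in $C^{S+2}(\overline Q)$, by \eqref{reg}. So $\B_cF=0$, and Lemma \ref{linuniq} gives $F=D_c(X,\varphi)$ with $X,\varphi\in H^{-\sigma}$ supported in $M$. For smooth $\Phi$ we have $R_{c_p}\Phi\to R_c\Phi$ in $H^{\sigma+1}(M)$. Passing to the limit in \eqref{g6}, we obtain
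$$
\seq{F,\Phi}=\seq{F,R_c\Phi}=\seq{(X,\varphi),D_c^*R_c\Phi}=0 .
$$
Thus $F=0$, a contradiction.
\end{proof}

\subsection{End of the proof of the stability estimate}
Take $k$ so large that the preceding lemmas apply and that, with $k'=k-6$,
$$
\theta:=\frac{k'-\ell-n}{k'+S}>\max\Big(\kappa,\frac12\Big).
$$
Suppose that Theorem \ref{main} fails. Then there are $c_1^p,c_2^p\in\mathscr C(m,k)$ for which \eqref{mainest} with $C=p$ fails for every gauge transformation. For the last assertion of the theorem, we suppose instead that $g_1^p=g_2^p$ and that the estimate fails whenever $\Psi=\mathrm{id}$. In both cases
$$
\delta_p:=\norm{\Lambda_{c_1^p}-\Lambda_{c_2^p}}_{(\ell)}\to0 .
$$
Along a subsequence, $c_j^p\to c_j$ in $C^{k-1}$, and $\Lambda_{c_1}=\Lambda_{c_2}$ by Lemma \ref{lin}. Apply to every $c_2^p$ the gauge transformation given by Lemma \ref{uniq}. Both sequences then converge in $C^{k-1}$ to the same triple $c=(g,A,V)$.

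We next make the difference solenoidal, as in \cite{CDS}. Let $X\in C^{k-5,1/2}(M)$ be a small vector field vanishing on $\p M$. Then $\Psi_X(x)=\exp_xX(x)$, formed with the reference metric, is a diffeomorphism of $M$ which fixes the boundary. The map
$$
C^{k-5,1/2}\times C^{k-1}\times C^{k-1}\ni(X,g',g'')\longmapsto\dive_{g'}(\Psi_X^*g'')\in C^{k-7,1/2}
$$
is $C^1$ near $(0,g,g)$, and it vanishes at every $(0,g',g')$. Its derivative in $X$ at $(0,g,g)$ is $X\mapsto\dive_g\Lie_Xg$. With the Dirichlet condition this is an isomorphism, by Korn's inequality and the Schauder estimates.

The implicit function theorem gives $X_p\to0$ such that $\Psi_{X_p}^*g_2^p$ has zero $g_1^p$-divergence. By its uniqueness assertion, $X_p=0$ if $g_1^p=g_2^p$. A scalar Dirichlet problem then gives $\varphi_p$, vanishing on $\p M$, such that
$$
F^p=(c_2^p)^{\Psi_{X_p},\,e^{i\varphi_p}}-c_1^p
$$
is solenoidal for $g_1^p$. Moreover $F^p\to0$ in $C^{k'}(M)$. By gauge invariance and Lemmas \ref{linstab} and \ref{lin},
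\begin{equation}\label{last}
\norm{F^p}_{-S}\le C\delta_p+C\norm{F^p}_{C^\ell(M)}^2 .
\end{equation}
Since $F^p$ is bounded in $H^{k'}(M)$, duality and interpolation on $M$ give
$$
\norm{F^p}_{L^2}^2\le C\norm{F^p}_{-S}\norm{F^p}_{H^S(M)}\le C\norm{F^p}_{-S}\norm{F^p}_{L^2}^{1-S/k'}
$$
and
$$
\norm{F^p}_{C^\ell(M)}\le C\norm{F^p}_{H^{\ell+n}(M)}\le C\norm{F^p}_{L^2}^{1-(\ell+n)/k'}.
$$
Hence $\norm{F^p}_{C^\ell(M)}\le C\norm{F^p}_{-S}^\theta$. As $2\theta>1$ and $F^p\to0$, the last term of \eqref{last} can be absorbed for large $p$. We obtain
$$
\norm{F^p}_{C^0(M)}\le C\delta_p^\theta\le C\delta_p^\kappa ,
$$
with $C$ independent of $p$. If $g_1^p=g_2^p$, both diffeomorphisms used above are the identity. This contradicts the choice of the sequences and proves Theorem \ref{main}.\qed

\begin{proof}[Proof of Corollary \ref{cor}]
Apply Theorem \ref{main} with $\G=\{g\}$ and $\ell=2$. The form $G^{-1}dG$ is closed, which gives the first estimate. If $M$ is simply connected and $\p M$ is connected, then $G=e^{i\varphi}$ with $\varphi|_{\p M}=0$. In that case $\norm{A_1^s-A_2^s}_{L^2}\le\norm{A_1-A_2-d\varphi}_{L^2}$.
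\end{proof}

\section{Optimality of the stability estimate}\label{s7}

In this section we prove Theorem \ref{sharp}. The metric is fixed and $A=0$.

\subsection{Preliminary estimates}
For $|\operatorname{Im}z|=1$ let $R(z)=(-\Delta_g-z)^{-1}$ be the Dirichlet resolvent. Let $\mathcal P(z)f$ be the solution of $(-\Delta_g-z)u=0$ with boundary value $f$. We have $\norm{R(z)}_{L^2\to L^2}\le1$, and $\norm{R(z)}_{L^2\to H^j}\le C|z|^{j/2}$ for $j=1,2$. Also $\mathcal P(z)^*=-\p_\nu R(\overline z)$ and $\norm{\p_\nu u}_{L^2(\p M)}^2\le C\norm u_{H^1}\norm u_{H^2}$. Hence $\norm{\mathcal P(z)}_{L^2\to L^2}\le C|z|^{3/4}$.

For $\norm V_\infty\le1/2$, the elliptic DN maps of $-\Delta_g-V-z$ and $-\Delta_g-z$ differ by the Born series $-\sum_{J\ge1}B_J(z)$, where
\begin{equation}\label{born}
B_J(z)=\mathcal P(\overline z)^*V(R(z)V)^{J-1}\mathcal P(z),\qquad\norm{B_J(z)}_{L^2\to L^2}\le C|z|^{3/2}\norm V_\infty^J .
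\end{equation}
Extend $f\in H^{2,1}_0(\Sigma)$ boundedly to a function supported in $0\le t\le2T$, and take the Fourier--Laplace transform in $t$. Plancherel's theorem gives
\begin{equation}\label{odd}
\norm{\Lambda_{0,V}-\Lambda_{0,-V}}\le C\sup_{\operatorname{Im}z=1}|z|^{-2}\sum_{J\text{ odd}}\norm{B_J(z)} .
\end{equation}

\subsection{Failure of Lipschitz stability}
In an interior chart take $V_\mu=\mu^{-k}\chi(x)\cos(\mu x^1)$, with a real cutoff $\chi\ne0$. The interior elliptic estimate gives
$$
\norm{\nabla\mathcal P(z)f}_{L^2(\supp\chi)}\le C|z|^{1/2}\norm{\mathcal P(z)f}_{L^2(M)} .
$$
One integration by parts in $x^1$ then yields $\norm{B_1(z)}\le C\mu^{-k-1}|z|^2$. By \eqref{born}, the terms with $J\ge3$ contribute $O(\mu^{-3k})$ to \eqref{odd}. This proves (a).

\subsection{Failure of H\"older stability}
Let $M=[-3,3]\times(\R/2\pi\mathbb Z)^{n-1}$ and $g=dr^2+\rho(r)^2|d\theta|^2$, where $\rho$ is smooth, positive and even, and
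$$
\rho=1\text{ on }[0,1],\qquad\rho=1/10\text{ on }[3/2,2],\qquad\rho'(3)>0 .
$$
The boundary is strictly convex. With a real non-zero $\chi\in C_c^\infty((-1,1))$ put
$$
V_\mu=\mu^{-k}\chi(r)\cos\big(\mu(\theta_1+r/\sqrt3)\big).
$$
Only nearly radial waves pass through the two necks $3/2\le|r|\le2$. We show that an odd number of interactions with $V_\mu$ cannot turn such a wave into another one.

By \eqref{born} and \eqref{odd}, it suffices to prove that $\norm{B_J(z)}=O(\mu^{-\infty})$ for each fixed odd $J$, uniformly for $|z|$ bounded by any fixed power of $\mu$.

\emph{Step 1: separation of variables.} On the Fourier mode $p\in\mathbb Z^{n-1}$, the operator $-\Delta_g$ acts as $L_p=-\rho^{1-n}\p_r\rho^{n-1}\p_r+\rho^{-2}|p|^2$. Expanding the cosines writes $B_J$ as a sum of $2^J$ operators, each of which shifts the modes by a fixed amount. We are reduced to the following statement.

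Let $p_j=(l_j,p')$ for $0\le j\le J$, with $l_j-l_{j-1}=\pm\mu$. Let $u_0$ and $v$ solve $(L_{p_0}-z)u_0=0$ and $(L_{p_J}-\overline z)v=0$, with $L^2$ norms polynomially bounded in $\mu$. Define
$$
\phi_j=\chi\,e^{i(l_j-l_{j-1})r/\sqrt3}u_{j-1},\qquad u_j=(L_{p_j}-z)^{-1}\phi_j .
$$
Then $(\phi_J,v)=O(\mu^{-\infty})$, uniformly in all these data. Suppose, to the contrary, that $|(\phi_J,v)|\ge\mu^{-C}$ along a sequence $\mu\to\infty$. We pass to subsequences freely.

\emph{Step 2: the necks.} Suppose that $100|p_0|^2\ge\operatorname{Re}z+\mu$. On the necks $u_0''=\omega^2u_0$ with $\operatorname{Re}\omega\ge\sqrt\mu$. So $u_0$ and $u_0'$ are $O(\mu^{-\infty})$ on the middle thirds of the necks. Cutting off $u_0$ there and applying $(L_{p_0}-z)^{-1}$, we find that $u_0=O(\mu^{-\infty})$ in $L^2(-1,1)$. This is excluded, and the same argument applies to $v$.

Hence $100\,l_j^2\le\operatorname{Re}z-|p'|^2+\mu$ for $j=0,J$. Since $J$ is odd, $|l_J-l_0|\ge\mu$. For large $\mu$ we can therefore write
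\begin{equation}\label{cone}
\operatorname{Re}z-|p'|^2=\lambda^2,\qquad\lambda\ge4\mu,\qquad|l_0|,|l_J|\le\lambda/9 .
\end{equation}

\emph{Step 3: a finite reflection group.} In the $(\xi,l)$ plane let $\Gamma$ be the circle $\xi^2+l^2=\lambda^2$, and let $e=(1/\sqrt3,1)$. The reflection $(\xi,l)\mapsto(-\xi,l)$ and the orthogonal reflection reversing $e$ generate a group of order six. Let $\mathcal O\subset\Gamma$ be the orbit of $((\lambda^2-l_0^2)^{1/2},l_0)$. With $\alpha=\arcsin(l_0/\lambda)$, its polar angles are $\alpha$ and $\pi-\alpha$ modulo $2\pi/3$. Each of them is within $7$ degrees of a multiple of $60$ degrees. Consequently:
\begin{enumerate}
\item[(O1)] points of $\mathcal O$ have $|\xi|\ge\lambda/3$, and those with $l\ne l_0$ have $|l|\ge\lambda/2$;
\item[(O2)] the lines $\mathcal O+\R e$ meet $\Gamma$ only in $\mathcal O$, at angles bounded away from zero.
\end{enumerate}
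By (O2), a point within $o(\mu)$ of both $\Gamma$ and $\mathcal O+\R e$ is within $o(\mu)$ of $\mathcal O$.

Put $Z_j=\{\xi:(\xi,l_j)\in\mathcal O+\R e\}$. This is a finite set of numbers of size $O(\lambda)$. Say that a sequence which is polynomially bounded in $L^2(\R)$ is \emph{carried by} $Z_j$ if, for every $\epsilon>0$, its Fourier transform is $O(\mu^{-\infty})$ in $L^2$ outside the $\epsilon\mu$-neighborhood of $Z_j$. Multiplication by a fixed cutoff preserves this property.

\emph{Step 4: $\phi_j$ is carried by $Z_j$.} On $[-1,1]$ the operator $L_{p_j}-z$ has the symbol
$$
D_j(\xi)=\xi^2+l_j^2-\lambda^2-i .
$$
There $u_0$ is a combination of $e^{\pm i\omega r}$ with $\omega=(\lambda^2-l_0^2)^{1/2}+O(1/\lambda)$ and polynomially bounded coefficients. So $\chi u_0$ is carried by $Z_0$. Multiplication by $e^{i(l_j-l_{j-1})r/\sqrt3}$ shifts $Z_{j-1}$ to $Z_j$. It remains to show that if $\phi_j$ is carried by $Z_j$, then so is $\chi u_j$. Along a subsequence one of two cases occurs.

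In the first case, some point of $Z_j\times\{l_j\}$ is within $o(\mu)$ of $\Gamma$, and hence of $\mathcal O$. By (O1) the roots $\pm\omega$ of $D_j$ have imaginary part $O(1/\lambda)$. By the symmetry of $\mathcal O$, both roots are within $o(\mu)$ of $Z_j$. On $[-1,1]$ we have
$$
u_j=\mathcal F^{-1}(\mathcal F\phi_j/D_j)+c_+e^{i\omega r}+c_-e^{-i\omega r},
$$
where $\mathcal F$ is the Fourier transform. Since $|D_j|\ge1$ and $c_\pm$ are polynomially bounded, $\chi u_j$ is carried by $Z_j$.

In the second case, $Z_j\times\{l_j\}$ stays at distance at least $3\epsilon\mu$ from $\Gamma$, for some $\epsilon>0$. Let $b$ be a cutoff at scale $\mu$, equal to $1$ within $\epsilon\mu$ of $Z_j$ and supported within $2\epsilon\mu$ of it. On its support $|D_j|\ge\epsilon\lambda\mu$ and $|D_j'|\le C\lambda$. So the derivatives of order $N_0$ of $b/D_j$ are $O(\mu^{-N_0})$, for every $N_0$. Hence $w=\mathcal F^{-1}(b\,\mathcal F\phi_j/D_j)$ and its derivative are $O(\mu^{-\infty})$ away from $\supp\chi$.

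Take $\widetilde\chi\in C_c^\infty((-1,1))$ equal to $1$ near $\supp\chi$. Then $(L_{p_j}-z)(\widetilde\chi w)=\phi_j+O(\mu^{-\infty})$, and the resolvent bound gives $u_j=\widetilde\chi w+O(\mu^{-\infty})$. Again $\chi u_j$ is carried by $Z_j$.

\emph{Step 5: conclusion.} On $[-1,1]$ the function $v$ is a combination of $e^{\pm i\omega r}$, with $\omega=(\lambda^2-l_J^2)^{1/2}+O(1/\lambda)$. We know that $\phi_J$ is carried by $Z_J$ and that $|(\phi_J,v)|\ge\mu^{-C}$. So one of the points $(\pm(\lambda^2-l_J^2)^{1/2},l_J)\in\Gamma$ is within $o(\mu)$ of $\mathcal O+\R e$, and hence of $\mathcal O$. By (O1) and \eqref{cone} this forces $l_J=l_0+o(\mu)$, which contradicts $|l_J-l_0|\ge\mu$. This proves (b) and completes the proof of Theorem \ref{sharp}.\qed

\end{document}
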